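\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\DeclareMathOperator*{\EE}{\mathbb{E}}
\newcommand{\gen}{\langle S\rangle}
\newcommand{\W}{\widetilde W}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
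\title[Linear patterns in sparse multiplicative sets]
{Linear patterns of arbitrary complexity\\ in sparse multiplicative sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be any set of primes below $N$ that generates at least $N^{1-c}$ of the
integers below $N$. We show that a system of affine-linear forms of any finite
complexity takes values simultaneously composed of primes from $S$, unless a
real or a congruence condition forbids it. Here $c>0$ depends only on the
numbers of forms and variables, and nothing is assumed about the distribution of
$S$.

In particular, a multiplicative function that is non-zero at $N^{1-c_k}$ integers
below $N$ is non-zero along some $k$-term arithmetic progression. The proof
combines a polynomial bound for Gowers norms of Dirichlet convolutions with the
recently established zero-free half-plane for Dirichlet $L$-functions.
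\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $f$ be a multiplicative function, and let $\psi_1,\dots,\psi_k:\ZZ^d\to\ZZ$
be affine-linear forms whose linear parts are pairwise independent. The work of
Green, Tao and Ziegler \cite{GT,GTmob,GTZ} provides a method for studying the
correlations
\begin{equation}\label{eq:corr}
\sum_{\n}f(\psi_1(\n))\cdots f(\psi_k(\n)).
\end{equation}
Matthiesen \cite{M1,M2} carried it out for a large class of functions. Two
hypotheses are essential to her results. The first is that $f$ lives on a
positive proportion of the primes, in the sense that
\begin{equation}\label{eq:dens}
\sum_{p\leq x}|f(p)|\log p\gg x .
\end{equation}
The second is that the mean values of $f$ in arithmetic progressions are stable.

This paper concerns the question of whether \eqref{eq:corr} has any non-zero
terms. We answer it without the second hypothesis, and with \eqref{eq:dens}
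weakened to a condition that allows the support of $f$ to be sparse by a power.
For a set $S$ of primes, let $\gen$ denote the set of positive integers all of
whose prime factors lie in $S$. Any answer has to take account of the following
kind of obstruction.

\begin{example}
No prime divides all values of $n_1n_2(n_1+2n_2)$. However, if $S$ consists of
primes congruent to $1$ modulo $5$, then $n_1$, $n_2$ and $n_1+2n_2$ never lie in
$\gen$ simultaneously.
\end{example}

A set of $N^{1-c}$ primes below $N$ can be subject to as many as a constant times
$\log N$ independent restrictions of this type. The last of the following three
definitions covers all of them.

\begin{definition}
A set $S$ of primes not exceeding $N$ is \emph{$(N,c)$-dense} if
$|\gen\cap[1,N]|\geq N^{1-c}$.
\end{definition}

Every set of $N^{1-c}$ primes below $N$ is $(N,c)$-dense. At the other extreme,
so is the set of all primes below $(\log N)^{2/c}$, once $N$ is large.

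\begin{definition}
A \emph{system of size at most $N$} is a tuple $\Psi=(\psi_1,\dots,\psi_k)$ of
affine-linear forms on $\ZZ^d$ with pairwise linearly independent linear parts,
all of whose coefficients and constant terms are integers in $[-N,N]$. It is
\emph{positive} if the linear parts are simultaneously positive somewhere on
$\RR^d$.
\end{definition}

\begin{definition}\label{d:loc}
A system $\Psi$ is \emph{locally soluble in $\gen$} if for every integer $q\geq1$
there are $\n\in\ZZ^d$ and $u_1,\dots,u_k\in\gen$ such that
$$\psi_i(\n)\equiv u_i\pmod{qu_i}\qquad(1\leq i\leq k).$$
\end{definition}

Local solubility is clearly necessary for the existence of a point $\n$ with
$\Psi(\n)\in\gen^k$. Our main result is that it is sufficient.

\begin{theorem}\label{t:main}
Let $k,d\geq2$ and $\eps>0$. There are $c>0$ and $N_0$, depending only on $k$,
$d$ and $\eps$, with the following property. Let $N\geq N_0$, let $S$ be
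$(N,c)$-dense, and let $\Psi$ be a positive system of size at most $N$ that is
locally soluble in $\gen$. Then there is $T\in[N,\exp(N^{\eps})]$ such that
$$\#\big\{\n\in\ZZ^d\cap[-T,T]^d:\ \psi_1(\n),\dots,\psi_k(\n)\in\gen\big\}
\geq T^{d-\eps}.$$
\end{theorem}

Arithmetic progressions are never obstructed, and for them the proof gives the
following.

\begin{corollary}\label{c:ap}
For every $k\geq3$ there is $c>0$ such that the following holds for large $N$.
\begin{enumerate}
\item If $S$ is $(N,c)$-dense, then $\gen$ contains a non-trivial $k$-term
progression of square-free integers, all with the same number of prime factors.
\item If a multiplicative function is non-zero at $N^{1-c}$ or more integers in
$[1,N]$, then it is non-zero at all terms of some non-trivial $k$-term
progression.
\end{enumerate}
\end{corollary}

\subsection*{Aim and motivation}
Correlations such as \eqref{eq:corr} are studied largely because they yield
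local--global principles. If the forms $\psi_i$ are homogeneous, then the points
in Theorem \ref{t:main} give $S$-integral points on the complement of a
hyperplane arrangement, that is, solutions of simultaneous $S$-unit equations.
For $d=2$ this complement is the projective line with any number of rational
points removed. Skolem \cite{Sk} and Harari and Voloch \cite{HV} conjectured that
the solubility of such equations is decided by congruences. Theorem \ref{t:main}
proves a principle of this kind for every polynomially dense $S$.

The result has three limitations. Definition \ref{d:loc} and positivity impose
conditions at the primes of $S$ and at infinity, which Skolem's conjecture does
not, so we do not prove that conjecture. We obtain an asymptotic formula only for
a specially weighted count. Finally, systems with two parallel forms are
excluded, as they are in \cite{GT,M2}.

\subsection*{Strategy and related work}
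Beyond \eqref{eq:dens}, the case studied most closely is that in which $S$
consists of all primes up to $y$. The single equation $a+b=c$ is within reach of
the circle method. It was solved for $y\geq(\log N)^K$ by Lagarias and
Soundararajan \cite{LS} under GRH, and by Harper \cite{Ha} unconditionally.
Matthiesen and Wang \cite{MW} proved orthogonality to nilsequences in the same
range, but their application to general systems needs the $y$-smooth numbers to
have density at least $1/\log_8N$. The inverse theorem of Leng, Sah and Sawhney
\cite{LSS} is quasi-polynomial, and so loses too much for sets of density
$N^{-c}$. By Behrend's example \cite{Be}, no bound in Szemer\'edi's theorem
reaches that density either.

We therefore avoid nilsequences. Instead we bound Gowers norms of Dirichlet
convolutions directly, using the degree lowering method of Peluse \cite{P} and
Peluse--Prendiville \cite{PP}. The principle that bilinear structure excludes
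minor arc correlations goes back to Vinogradov and to Daboussi \cite{DD}; for
Gowers norms see Frantzikinakis and Host \cite{FH}. The idea of absorbing the
conductors of exceptional characters into a $W$-trick is taken from
\cite[\S5]{M1}.

We use one deep external result, from a recent preprint.

\begin{theorem}[OpenAI {\cite[Theorem 1.1]{QRH}}]\label{t:qrh}
No Dirichlet $L$-function, including $\zeta(s)$, has a zero in the half-plane
$\Re s>7/8$.
\end{theorem}

It enters only through Lemma \ref{l:large}. Any fixed zero-free half-plane would
serve, with different numerical exponents.

\subsection*{Notation}
We write $[X]=\{1,\dots,X\}$ and $\widehat g(\xi)=\sum_ng(n)e(\xi n)$, and
$\|\xi\|$ is the distance from $\xi$ to $\ZZ$. Dirichlet convolution is denoted by
$*$, complex conjugation by $\mathcal C$, and Ramanujan's sum by $c_r(n)$. All
Dirichlet characters $\chi$ are primitive, with conductor $q_\chi$, and are
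multiplied as characters of $\Zh^\times$. For finitely supported $g$ on $\ZZ$ we
put $\partial_hg(n)=g(n)\overline{g(n+h)}$ and
$\partial_{\h}=\partial_{h_1}\cdots\partial_{h_s}$, and we use the unnormalised
norm
$$\|g\|_{U^s}^{2^s}=\sum_{n\in\ZZ,\ \h\in\ZZ^s}\partial_{\h}g(n).$$
On a finite cyclic group, the sums are replaced by averages.

\subsection*{Convention}
Implied constants may depend on $k$ and $d$, and in Section \ref{s:gowers} on $s$.

\section{Outline of the argument}
We first find a scale $Y$ at which $S$ contains $Y^{1-o(1)}$ primes. We then look
for solutions in which each $\psi_i(\n)$ is a fixed multiplier $\gamma_i$ times a
product of $M$ of these primes. Such products have size about $X=Y^M$, and they
have density $X^{-o(1)}$ as long as $M=Y^{o(1)}$. They factor at many scales.
Section \ref{s:gowers} shows that, as a result, their linear correlations are
determined up to a power saving by their distribution to moduli below some
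$R=X^{\kappa}$.

These moduli are far larger than $Y$. Even so, Theorem \ref{t:qrh} implies that
very few characters of conductor at most $R$ correlate with our primes. After
thinning the set of primes, each such character is either constant on it or has
no effect on products of $M$ factors. The constant characters form a group of
rank $o(\log Y)$. There are more dyadic choices for $M$ than this, so we can
choose $M$ such that their conductors all divide one integer of size $R^{o(1)}$.
This is done in Section \ref{s:primes}.

Section \ref{s:W} turns local solubility into a residue class for $\n$ on which
the constant characters cause no obstruction. In Section \ref{s:model} we replace
the products of primes by a model built from periodic functions, and in Section
\ref{s:proof} we count solutions in the model.

\section{Gowers norms of Dirichlet convolutions}\label{s:gowers}
The aim of this section is the following estimate.

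\begin{proposition}\label{p:gowers}
For every $s\geq2$ there is an integer $C\geq2$ with the following property. Let
$D\geq2$ be an integer, let $A_j=D^{C^j}$ for $1\leq j\leq s$, and put
$A=A_1\cdots A_s$. Let $B\geq A^C$ be an integer and $X=AB$, and suppose that the
divisor function $d_{s+1}$ is at most $D$ on $[X]$. Let $\alpha_j$ and $\beta$ be
$1$-bounded functions supported on $[A_j]$ and $[B]$ respectively. If
\begin{equation}\label{eq:major}
|\widehat\beta(a/q+\theta)|\leq B/A\qquad
(a\in\ZZ,\ 1\leq q\leq A,\ |\theta|\leq A/B),
\end{equation}
then $\|\alpha_1*\dots*\alpha_s*\beta\|_{U^s}^{2^s}\leq X^{s+1}/D$.
\end{proposition}

We need two standard facts. The first is a consequence of the large sieve: if $g$
is $1$-bounded and supported on $[B]$, then
\begin{equation}\label{eq:spec}
\{\xi:|\widehat g(\xi)|\geq\eta B\}\ \text{is covered by $O(\eta^{-2})$ arcs of
length $1/B$.}
\end{equation}
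The second is the Cauchy--Schwarz inequality for box norms. If $g,b_1,\dots,b_r$
are functions on a product of $r$ finite sets, and $b_i$ is $1$-bounded and
independent of the $i$-th coordinate, then
\begin{equation}\label{eq:box}
\Big|\EE_{\y}g(\y)\prod_ib_i(\y)\Big|^{2^r}\leq
\EE_{\y^0,\y^1}\prod_{\omega\in\{0,1\}^r}
\mathcal C^{|\omega|}g(y_1^{\omega_1},\dots,y_r^{\omega_r}).
\end{equation}

Each factor $\alpha_j$ will be used to lower the order of the norm by one.

\begin{lemma}[Degree lowering]\label{l:lower}
For every $s\geq3$ there is $C_0$ with the following property. Let
$0<\delta\leq1/2$, and let $X=AB$ for integers $A,B$ with
$\delta^{-C_0}\leq A\leq B^{1/C_0}$. Let $\alpha$ and $\beta$ be supported on
$[A]$ and $[B]$, and suppose that $\alpha$, $\beta$ and $F=\alpha*\beta$ are
$1$-bounded. Then
$$\|F\|_{U^s}^{2^s}\geq\delta X^{s+1}\quad\Longrightarrow\quad
\|F\|_{U^{s-1}}^{2^{s-1}}\geq A^{-C_0}X^{s}.$$
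\end{lemma}

\begin{proof}
Put $r=s-2$. We have
$\|F\|_{U^s}^{2^s}=\sum_{\h\in\ZZ^r}\|\partial_{\h}F\|_{U^2}^4$, and each term is
at most $X^2\sup|\widehat{\partial_{\h}F}|$. Hence there are a set
$\mathcal H\subset(-X,X)^r$ of $\gg\delta X^r$ integer points and a function
$\vartheta:\ZZ^r\to\RR/\ZZ$ such that
\begin{equation}\label{eq:freq}
|\widehat{\partial_{\h}F}(\vartheta(\h))|\gg\delta X\qquad(\h\in\mathcal H).
\end{equation}
For $\omega\in\{0,1\}^r$ write $\omega\vv=(\omega_1v_1,\dots,\omega_rv_r)$, and
define
$$\Theta(a,\x,\vv)=\sum_{\omega\in\{0,1\}^r}(-1)^{|\omega|}
\vartheta(\x+a\,\omega\vv).$$
We call $(a,\x,\vv)\in[A]\times\ZZ^r\times(-B,B)^r$ \emph{proper} if all the
points $\x+a\,\omega\vv$ lie in $\mathcal H$.

\medskip\noindent\emph{Step 1: A functional equation.}
By \eqref{eq:freq}, there is a $1$-bounded function $\lambda$ supported on
$\mathcal H$ with
$$\Big|\sum_{a,b,\h}\alpha(a)\beta(b)\lambda(\h)e(ab\,\vartheta(\h))
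\prod_{\omega\neq\mathbf0}\mathcal C^{|\omega|}F(ab+\omega\cdot\h)\Big|
\gg\delta^2X^{r+1}.$$
Substitute $\h=\x+a\y$ and $b=z-y_1-\dots-y_r$, and average over $\y\in[B]^r$.
Only $O(X^r)$ values of $\x$ and $O(B)$ values of $z$ contribute. The argument
$ab+\omega\cdot\h$ is now independent of $y_i$ whenever $\omega_i=1$. Thus
\eqref{eq:box}, applied for fixed $a,\x,z$, removes every copy of $F$.

After an application of H\"older's inequality we move the sum over $z$ inside,
put $\vv=\y^1-\y^0$, and rename $\x+a\y^0$ as $\x$. This gives
$$\sum_{(a,\x,\vv)\text{ proper}}
\big|\widehat{\partial_{-\vv}\beta}\big(a\,\Theta(a,\x,\vv)\big)\big|
\gg\delta^{O(1)}AX^rB^{r+1}.$$
By \eqref{eq:spec} and the pigeonhole principle, there are
$\gg\delta^{O(1)}B^r$ vectors $\vv$ for which one can find $\xi=\xi(\vv)$ and a
set $\mathcal G_{\vv}$ of $\gg\delta^{O(1)}AX^r$ pairs $(a,\x)$, such that
$(a,\x,\vv)$ is proper and
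\begin{equation}\label{eq:fe}
\|a\,\Theta(a,\x,\vv)-\xi\|\leq1/B .
\end{equation}

\medskip\noindent\emph{Step 2: The frequency $\xi$ is nearly rational.}
Fix such a $\vv$. Let $\mathcal G\subset\mathcal G_{\vv}$ have $\varrho AX^r$
elements, and let $\omega\in\{0,1\}^r$. The map $(a,\x)\mapsto\x+a\,\omega\vv$
takes $O(X^r)$ values on $\mathcal G$. If $\varrho^2A$ is large, then by
Cauchy--Schwarz there are $\gg\varrho^2A^2X^r$ pairs of distinct points of
$\mathcal G$ with the same image. Hence there is $u_\omega\in[A]$ such that
$\gg\varrho^2AX^r$ points of $\mathcal G$ stay in $\mathcal G$ after translation
by $u_\omega(1,-\omega\vv)$.

We apply this once for each $\omega$, as we may because $A\geq\delta^{-C_0}$. We
obtain a point $(a,\x)$ such that $\mathcal G_{\vv}$ contains
$$(a_\sigma,\x_\sigma)=(a,\x)+\sum_{\omega\in\sigma}u_\omega(1,-\omega\vv)$$
for every subset $\sigma$ of $\{0,1\}^r$. The point
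$\x_\sigma+a_\sigma\,\omega\vv$ does not depend on whether $\omega\in\sigma$.
Therefore
$$\sum_\sigma(-1)^{|\sigma|}\Theta(a_\sigma,\x_\sigma,\vv)=0 .$$
Multiplying by $\Pi=\prod_\sigma a_\sigma$ and using \eqref{eq:fe}, we find that
$\|q\xi\|\leq A^{O(1)}/B$, where
$$q=\Pi\sum_\sigma\frac{(-1)^{|\sigma|}}{a_\sigma}
=\Pi\int_0^\infty e^{-at}\prod_\omega(1-e^{-u_\omega t})\,\mathrm dt .$$
The first expression shows that $q$ is an integer of size $A^{O(1)}$, and the
second shows that it is positive. By \eqref{eq:fe} again, for every
$(a,\x)\in\mathcal G_{\vv}$ the number $\Theta(a,\x,\vv)$ lies within
$A^{O(1)}/X$ of a rational with denominator at most $A^{O(1)}$.

\medskip\noindent\emph{Step 3: Conclusion.}
The set of such numbers is covered by $A^{O(1)}$ arcs of length $1/(AX)$. We may
therefore fix $a$, $\x$ and one arc which contains $\Theta(a,\x,\vv)$ for at
least $A^{-O(1)}X^r$ proper triples $(a,\x,\vv)$. Regard $\Theta$ as a function
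of $\h=\x+a\vv\in\mathcal H$. One of its terms is $\pm\vartheta(\h)$, and each of
the others is independent of some $h_i$. Moving the frequency in \eqref{eq:freq}
by $1/(AX)$ changes the left hand side by $O(X/A)$. Hence there are functions
$\vartheta_i(\h)$, with $\vartheta_i$ independent of $h_i$, such that
$$A^{-O(1)}X^{r+2}\leq
\sum_{\h}\Big|\widehat{\partial_{\h}F}\Big(\sum_i\vartheta_i(\h)\Big)\Big|^2
=\sum_{l,n}\sum_{\h}\partial_{\h}\partial_lF(n)\prod_ie(-l\vartheta_i(\h)).$$
We may regard the inner sum as a sum over $Z^r$, where $Z=\ZZ/4sX\ZZ$. Its
summand is $\mathcal C^r\partial_lF(n+h_1+\dots+h_r)$ times $1$-bounded factors,
each independent of some $h_i$. By \eqref{eq:box} the inner sum is
$O(X^r\|\partial_lF\|_{U^r(Z)})$. The lemma now follows from H\"older's
inequality and the identity
$\sum_l\|\partial_lF\|_{U^r}^{2^r}=\|F\|_{U^{r+1}}^{2^{r+1}}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:gowers}]
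The function $F=D^{-1}\alpha_1*\dots*\alpha_s*\beta$ is $1$-bounded. For each $j$
it is the convolution of $\alpha_j$ with a $1$-bounded function on $[X/A_j]$. If
the conclusion fails, then $\|F\|_{U^s}^{2^s}\geq D^{-2^s-1}X^{s+1}$. For $C$
large we may apply Lemma \ref{l:lower} with $A_1,\dots,A_{s-2}$ in turn. This
gives $\|F\|_{U^2}^4\geq\delta X^3$ with $\delta=A^{-1/10}$, so that
$|\widehat F(\theta)|\geq\delta X$ for some $\theta$.

Now $F=\alpha*\beta$ with $\alpha$ $1$-bounded on $[A]$. Thus
$|\widehat\beta(a\theta)|\geq\delta B/2$ for at least $\delta A/2$ values
$a\in[A]$. By \eqref{eq:spec}, two of them, $a\neq a'$, satisfy
$\|(a-a')\theta\|\leq1/B$. Then $\|(a-a')a\theta\|\leq A/B$, and the frequency
$a\theta$ contradicts \eqref{eq:major}.
\end{proof}

\section{Arbitrary sets of primes in progressions}\label{s:primes}
If Theorem \ref{t:main} is false, then for some $\eps$ it has a sequence of
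counterexamples with $N\to\infty$ and $c\to0$. From now on we work along such a
sequence, and $o(1)$ refers to it. Since increasing $c$ weakens the hypothesis,
we may assume that $c\geq1/\log\log N$.

\subsection{Choice of scale}
\begin{lemma}\label{l:scale}
There are an integer $Y\leq N$ and a number $\Delta$ such that
\begin{equation}\label{eq:Delta}
\log N\leq\Delta=Y^{o(1)}
\end{equation}
and $|S\cap(Y,2Y]|\geq Y/\Delta$.
\end{lemma}

\begin{proof}
Rankin's trick gives $N^{1-c}\leq N^{1-2c}\prod_{p\in S}(1-p^{2c-1})^{-1}$, and
hence $\sum_{p\in S}p^{2c-1}\gg c\log N$. The primes up to
$Y_0=\lceil(\log N)^{1/(4c)}\rceil$ contribute $O(c^{-1}\sqrt{\log N})$ to this
sum. If $|S\cap(Y,2Y]|<Y^{1-3c}$ for every $Y=2^jY_0$, then the other primes
contribute $O(1/c)$, which is impossible. So some such $Y$ has
$|S\cap(Y,2Y]|\geq Y^{1-3c}$, and we take $\Delta=Y^{4c}$.
\end{proof}

\subsection{Large values of character sums}
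We call a family of pairs $(\chi,t)$, with $t\in\RR$, \emph{separated} if any two
members with the same character have $|t-t'|\geq1$. The next lemma is proved by
the method of Hal\'asz and Montgomery \cite{Mo}.

\begin{lemma}\label{l:large}
Let $\mathcal Q$ be a set of at least $\delta Y$ primes in $(Y,2Y]$, and let
$\tau^2\delta\geq Y^{-1/20}$. Let $(\chi_j,t_j)_{j\leq J}$ be a separated family
with $q_{\chi_j},|t_j|\leq\exp(Y^{1/100})$ and
$|\EE_{p\in\mathcal Q}\chi_j(p)p^{it_j}|\geq\tau$. Then
$J\ll\tau^{-2}\delta^{-1}$.
\end{lemma}

\begin{proof}
Fix a smooth function $w\geq\1_{[1,2]}$ supported in $[1/2,3]$. By the explicit
formula and Theorem \ref{t:qrh},
$$\sum_n\Lambda(n)\chi_j(n)\overline{\chi_l(n)}n^{i(t_j-t_l)}w(n/Y)
\ll\frac{Y\1_{\chi_j=\chi_l}}{1+|t_j-t_l|^2}+Y^{7/8+1/100}.$$
For suitable $z_j$ of modulus $1$, the Cauchy--Schwarz inequality now gives
$$(J\tau|\mathcal Q|)^2\leq|\mathcal Q|\sum_n\Lambda(n)w(n/Y)
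\Big|\sum_jz_j\chi_j(n)n^{it_j}\Big|^2
\ll|\mathcal Q|(JY+J^2Y^{9/10}).$$
Thus $J\tau^2\delta\ll1+JY^{-1/10}$, and the claim follows.
\end{proof}

We call $\chi$ \emph{small} if $q_\chi\leq\exp(Y^{1/200})$. We call it
\emph{flat} on a set of primes if it is constant and non-zero there.

\begin{lemma}\label{l:reg}
There is a set $\PP\subset S\cap(Y,2Y]$ with $|\PP|\geq Y/\Delta^3$ such that
every small character which takes one non-zero value on more than two thirds of
$\PP$ is flat on $\PP$.
\end{lemma}

\begin{proof}
Begin with $\PP_0=S\cap(Y,2Y]$. If a character $\chi_{j+1}$ violates the
conclusion for $\PP_j$, let $\PP_{j+1}$ be the part of $\PP_j$ on which it takes
its popular value. All members of the group generated by $\chi_1,\dots,\chi_j$
are flat on $\PP_j$, so this group does not contain $\chi_{j+1}$. Its order is
therefore at least $2^j$. For $j\leq\lceil4\log\Delta\rceil$, Lemma \ref{l:large}
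with $\tau=1$ gives $2^j\ll(3/2)^j\Delta$. As $4\log(4/3)>1$, the process stops
with $j\leq4\log\Delta$, and then $(2/3)^j\geq\Delta^{-2}$.
\end{proof}

We fix this set $\PP$ and replace $\Delta$ by $\Delta^3$. Then \eqref{eq:Delta}
still holds, and $|\PP|\geq Y/\Delta$. From now on `flat' means flat on $\PP$,
and we write
$$P(\chi,t)=\EE_{p\in\PP}\chi(p)p^{it}.$$

\begin{lemma}\label{l:gap}
Let $\chi$ be small and $|t|\leq\exp(Y^{1/200})$. If
$|P(\chi,t)|>1-\Delta^{-20}$, then $\chi$ is flat and $|t|\leq1$.
\end{lemma}

\begin{proof}
For some $z$ of modulus $1$ we have
$\EE_{p\in\PP}|\chi(p)p^{it}-z|^2\leq2\Delta^{-20}$. Hence
$|\chi(p)p^{it}-z|\leq3\Delta^{-10}$ on a set $\mathcal Q\subset\PP$ with
$|\mathcal Q|\geq\frac79|\PP|$. For $j\leq\Delta^9$, the average of
$\chi^j(p)p^{ijt}$ over $\mathcal Q$ has modulus at least $1/2$. By Lemma
\ref{l:large}, a separated family of these pairs $(\chi^j,jt)$ has $O(\Delta)$
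members.

It follows that $\chi$ has order $O(\Delta)$. It also follows that
$|t|\leq\Delta^{-6}$, since otherwise the multiples $j$ of
$\lceil\Delta^6\rceil$ would give a separated family. The values of $\chi$ on
$\mathcal Q$ are thus within $O(\Delta^{-6})$ of one another, and so are equal.
Lemma \ref{l:reg} completes the proof.
\end{proof}

\subsection{Choice of the number of prime factors}
Let $C$ be the constant of Proposition \ref{p:gowers} for $s=k$. Given a positive
integer $m_0$, put
$$D=(2Y)^{m_0},\qquad m_1=(C+\dots+C^k)m_0,\qquad A=(2Y)^{m_1},\qquad R=A^2 .$$
Let $G$ be the group generated by the flat characters of conductor at most $R$,
and let $Q$ be the least common multiple of the conductors of its members.

\begin{lemma}\label{l:m0}
One can choose $m_0$ with $\Delta^{100k}\leq m_0=Y^{o(1)}$ such that
$|G|\leq\Delta^2$ and $Q=R^{o(1)}$.
\end{lemma}

\begin{proof}
The group generated by all small flat characters has order at most $\Delta^2$.
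Otherwise $O(\log\Delta)$ of them would generate a group of order greater than
$\Delta^2$, contrary to Lemma \ref{l:large}.

Let $I=\lceil(\log\Delta\log Y)^{1/2}\rceil$, and consider the values
$m_0=2^i\lceil\Delta^{100k}\rceil$ for $0\leq i<I$. They are all $Y^{o(1)}$.
Denote the corresponding objects by $R_i,G_i,Q_i$, and let $G_{-1}$ be trivial.
The group $G_i$ is generated over $G_{i-1}$ by $n_i\leq\log_2[G_i:G_{i-1}]$
characters of conductor at most $R_i$. Since $\log R_i$ doubles at each step,
$$\sum_{i<I}\frac{\log Q_i}{\log R_i}\leq\sum_{i<I}\sum_{l\leq i}n_l2^{l-i}
\leq2\sum_{l<I}n_l\ll\log\Delta=o(I).$$
One of the terms on the left is therefore $o(1)$.
\end{proof}

We fix this $m_0$. Let $K$ be a sufficiently large constant, depending on $k$ and
$d$. Choose $m$ with $Km_1\leq m<Km_1+|G|$ such that $|G|$ divides $M=m+m_1$, and
put
$$B=2(2Y)^m,\qquad X=AB .$$
The logarithms of $D$, $A$, $R$ and $X$ are all comparable. Moreover,
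\begin{equation}\label{eq:sizes}
M=Y^{o(1)},\qquad\log X=Y^{o(1)},\qquad N\leq\exp(\Delta^{3k})=X^{o(1)} .
\end{equation}

\section{$W$-trick}\label{s:W}
Let $W$ be the product of $Q$, of all primes $p\leq\Delta$, and of the absolute
values of all non-zero minors of the $k\times(d+1)$ matrix formed by the
coefficients and constant terms of $\Psi$. Then $W=X^{o(1)}$. If $p\nmid W$, then
$p>k$ and the linear parts of the $\psi_i$ are pairwise independent modulo $p$.

The integers $u_i$ in Definition \ref{d:loc} may be arbitrarily large. The main
task in this section is to make them small.

\begin{proposition}\label{p:W}
There are $\gamma_1,\dots,\gamma_k\in\gen$ and $\n_0\in\ZZ^d$ with the following
properties, where $\W=W\gamma_1\cdots\gamma_k$.
\begin{enumerate}
\item We have $\W=X^{o(1)}$, and $|\log(\gamma_i/\gamma_j)|\leq\Delta^4$ for all
$i,j$.
\item If $\n\equiv\n_0\pmod{\W^2}$, then each $\psi_i(\n)/\gamma_i$ is an integer
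coprime to $\W$ at which every $\chi\in G$ takes the value $1$.
\end{enumerate}
\end{proposition}

\begin{proof}
By a \emph{local solution} we mean a point $\n=(\n_p)_p\in\Zh^d$ together with
$u_1,\dots,u_k\in\gen$, such that each $x_i=\psi_i(\n)/u_i$ lies in $\Zh^\times$
and is annihilated by $G$. A local solution exists. Indeed, we may apply
Definition \ref{d:loc} with $q=W\prod_{p\in S}p$, and at each $p\nmid q$ choose
any $\n_p$ at which all the forms are units. Take a local solution for which
$u_1\cdots u_k$ is minimal. We consider two operations that decrease this
product.

\emph{Deletion.} Suppose that $p\nmid W$ divides $u_1\cdots u_k$. Remove all
factors $p$ from the $u_i$, and replace $\n_p$ by a point at which all the forms
are units.

\emph{Narrowing.} Let $e=v_p(W)$. Suppose that $v<v'$ are consecutive members of
the set $\{0,v_p(u_1),\dots,v_p(u_k)\}$ with $v'-v\geq2e+2$, and let
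$I=\{i:v_p(u_i)\geq v'\}$. Choose a maximal subset $I_0\subset I$ of forms with
independent linear parts. By Cramer's rule there is $\n'\in p^{v'-e}\ZZ_p^d$ such
that $\psi_i(\n_p-\n')=0$ for $i\in I_0$. For the other $i\in I$, the value
$\psi_i(\n_p-\n')$ is, up to sign, a quotient of two minors, and its valuation is
at least $v'-e>e$. So it vanishes as well.

Now replace $\n_p$ by $\n_p-\n'+\n'/p$, and replace $u_i$ by $u_i/p$ for
$i\in I$. This divides $\psi_i(\n_p)$ by $p$ if $i\in I$, and multiplies it by an
element of $1+p^{e+1}\ZZ_p$ otherwise. The chosen gap shrinks by one and the
other gaps are unchanged. The operation can therefore be performed $v'-v-2e-1$
times on this gap.

Each operation keeps the $x_i$ in $\Zh^\times$. It multiplies the image of
$(x_1,\dots,x_k)$ in the dual of $G^k$ by an element that does not depend on
which other operations of the same kind have been performed. Among any $|G|^k$
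elements of this group, some non-empty subfamily has trivial product. By
minimality, fewer than $|G|^k\leq\Delta^{2k}$ operations of each kind are
available. Since all primes of $S$ are at most $N$, it follows that
$$u_i\leq W^{3k}N^{(k+1)\Delta^{2k}}=X^{o(1)}.$$

It remains to balance the sizes. Choose distinct primes $p_1,\dots,p_k\in\PP$ not
dividing $Wu_1\cdots u_k$. Put $\gamma_i=u_ip_i^{|G|j_i}$, where $j_i\geq0$ is
minimal subject to $\gamma_i\geq\max_lu_l$. Then (1) holds. As $p_i\nmid W$, we
can change $\n_{p_i}$ so that $\psi_i$ has valuation $|G|j_i$ there and the other
forms are units. This gives a local solution with the $\gamma_i$ in place of the
$u_i$. Any $\n_0\in\ZZ^d$ congruent to it modulo $\W^2$ satisfies (2).
\end{proof}

\section{Comparison with a periodic model}\label{s:model}

\subsection{The weights}
Let $\ell=m+2$. Let $\Omega$ be the set of pairs $(\chi,t)$ with $q_\chi\leq R$,
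$t\in\frac{2\pi}{\ell}\ZZ$ and $|t|\leq R$, so that $|\Omega|\leq R^4$. Define
$$\Omega_0=\{(\chi,t)\in\Omega:\chi\in G,\ |t|\leq1\},\qquad
\Omega_1=\{(\chi,t)\in\Omega:|P(\chi,t)|\geq Y^{-1/50}\}.$$
Then $\Omega_0\subset\Omega_1$, and $|\Omega_1|\leq Y^{1/20}$ by Lemma
\ref{l:large}. We call a prime of $\PP$ \emph{usable} if it divides neither $\W$
nor the conductor of a character occurring in $\Omega_1$. All but $O(Y^{1/10})$
primes of $\PP$ are usable.

Let $L=\lfloor Y/(10kM^2\Delta)\rfloor=Y^{1-o(1)}$. Choose at random $m$ disjoint
blocks $\mathcal B_1,\dots,\mathcal B_m$, each consisting of $L$ usable primes,
and let $P_l(\chi,t)$ be the average of $\chi(p)p^{it}$ over $\mathcal B_l$. Since
$|\Omega|=\exp(Y^{o(1)})$, Hoeffding's inequality for sampling without
replacement \cite{Ho} shows that the blocks can be fixed so that
\begin{equation}\label{eq:blocks}
|P_l(\chi,t)-P(\chi,t)|\leq Y^{-1/4}\qquad(l\leq m,\ (\chi,t)\in\Omega).
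\end{equation}
Put $\mathcal B=\bigcup_l\mathcal B_l$ and $\lambda(\chi,t)=\max_l|P_l(\chi,t)|$.
Let $\beta$ be the uniform probability measure on the products $p_1\cdots p_m$
with $p_l\in\mathcal B_l$.

Some interval $(Y_1,Y_1+Y/M]\subset(Y,2Y]$ contains at least $Y/(2M\Delta)$ usable
primes outside $\mathcal B$. From these we form $km_1$ further disjoint blocks of
size $L$, and we assign $m_1$ of them to each $i\leq k$. Let $\alpha_i$ be the
uniform probability measure on the products of one prime from each block assigned
to $i$. Thus $\alpha_i*\beta$ is supported on products of $M$ distinct primes of
$S$, and is bounded by $L^{-M}=X^{-1+o(1)}$.

\subsection{The model}
We approximate $\beta$ by truncated Ramanujan expansions, in the manner of
Heath-Brown \cite{HB}. For $(\chi,t)\in\Omega_1$ put
$$\rho_\chi(x)=\frac{q_\chi\W}{\phi(q_\chi\W)}\,\overline{\chi(x)}\,\1_{(x,\W)=1},
\qquad b_r(\chi,t)=\sum_n\beta(n)\chi(n)n^{it}c_r(n),$$
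$$\Phi_{\chi,t}(x)=\rho_\chi(x)\sum_{r\leq R,\ (r,q_\chi\W)=1}
b_r(\chi,t)\frac{c_r(x)}{\phi(r)} .$$
Let $\eta:\RR\to[0,1]$ be smooth, equal to $1$ on $[m\log Y,m\log2Y]$, supported
within distance $\log2$ of this interval, and such that $\eta^{(j)}\ll_j1$. The
model is the function
$$\beta^\sharp(x)=\frac{\eta(\log x)}{\ell x}
\sum_{(\chi,t)\in\Omega_1}x^{-it}\Phi_{\chi,t}(x),$$
which is supported on $[B]$.

\begin{lemma}\label{l:b}
Let $\kappa(r)=\prod_{p\mid r,\,p\in\mathcal B}(1+p/L)$. For $r\leq R$ we have
$$|b_r(\chi,t)|\leq\kappa(r)\lambda(\chi,t)^{m/2},$$
and $b_r(\chi,t)=0$ unless $r$ is cube-free. Moreover,
$|\beta|+|\beta^\sharp|\leq X^{o(1)}/B$.
\end{lemma}

\begin{proof}
We use the formula $c_r(n)=\sum_{e\mid(r,n)}e\mu(r/e)$. The sum
$\sum_{e\mid n}\beta(n)\chi(n)n^{it}$ vanishes unless $e$ is a product of primes
from distinct blocks $\mathcal B_l$. If there are $j$ such primes, then the sum
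is at most $L^{-j}\lambda^{m-j}$ in modulus, and $j\leq\log R/\log Y\leq m/2$.
This proves the first two claims. For the last, note that $\kappa(r)$,
$|\Omega_1|$, $|\rho_\chi|$, $B/Y^m$ and $B/L^m$ are at most $X^{o(1)}$, and that
$\sum_{r\leq R}|c_r(x)|/\phi(r)\leq\sum_{r\leq R}(r,x)/\phi(r)=X^{o(1)}$ for
$x\in[B]$.
\end{proof}

\begin{lemma}[Major arc estimate]\label{l:major}
If $q\leq A$, $(a,q)=1$ and $|\theta|\leq A/B$, then
$$\widehat\beta(a/q+\theta)-\widehat{\beta^\sharp}(a/q+\theta)\ll A^{-2}.$$
\end{lemma}

\begin{proof}
Let $g(n)=e(an/q)$ and $g^\chi(n)=\EE_{u\in\Zh^\times}g(un)\overline{\chi(u)}$.
Then $g=\sum_\chi g^\chi$, where $g^\chi=0$ unless $q_\chi\mid q$. We also have
$|g^\chi|\leq1$, and $g^\chi(pn)=\chi(p)g^\chi(n)$ for $p\nmid q$.

The function $h(u)=\eta(u)e(\theta e^u)$ is supported in an interval of length
less than $\ell$. Its Fourier coefficients
$h_t=\ell^{-1}\int h(u)e^{-itu}\,\mathrm du$ satisfy
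$h_t\ll\min(1,(A/|t|)^{10})$. Since $R=A^2$, we obtain
\begin{equation}\label{eq:betahat}
\widehat\beta(a/q+\theta)=\sum_{(\chi,t)\in\Omega}h_t\sum_n\beta(n)n^{it}g^\chi(n)
+O(A^{-2}).
\end{equation}
At least $m/2$ of the blocks $\mathcal B_l$ contain no prime factor of $q$.
Summing over these blocks first, we see that the inner sum is at most
$\lambda(\chi,t)^{m/2}$ in modulus. The pairs outside $\Omega_1$ therefore
contribute $O(R^4(2Y^{-1/50})^{m/2})$, which is $O(A^{-2})$ if $K$ is large.

Next, $\Phi_{\chi,t}\,g$ is a sum of at most $R$ functions, each of which has
period at most $R^4$ and size $R^{O(1)}$. Comparing sums with integrals gives
\begin{equation}\label{eq:sharphat}
\widehat{\beta^\sharp}(a/q+\theta)=\sum_{(\chi,t)\in\Omega_1}h_t
\EE_{x\in\Zh}\Phi_{\chi,t}(x)g(x)+O(R^{O(1)}Y^{-m}),
\end{equation}
and this error term is acceptable too.

Fix $(\chi,t)\in\Omega_1$. Write $q=q_1q_2$, where $q_2$ is the largest divisor of
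$q$ coprime to $q_\chi\W$, and factor $g=g_1g_2$ accordingly. We have
$$\EE_x\rho_\chi(x)g_1(x)=g_1^\chi(1)\qquad\text{and}\qquad
\EE_xc_r(x)g_2(x)=\1_{r=q_2}.$$
By the Chinese remainder theorem, the average in \eqref{eq:sharphat} is
$g_1^\chi(1)b_{q_2}(\chi,t)/\phi(q_2)$. Every $n$ in the support of $\beta$ is
coprime to $q_\chi\W$, and for such $n$ we have
$g^\chi(n)=g_1^\chi(1)\chi(n)c_{q_2}(n)/\phi(q_2)$. So the terms indexed by
$(\chi,t)$ in \eqref{eq:betahat} and \eqref{eq:sharphat} are equal.
\end{proof}

\subsection{Replacing the weights by the model}
As $\Psi$ is positive, Cramer's rule provides a real point with coordinates of
size at most $N^{O(1)}$ at which all the linear parts are at least $1$. Let
$\mathfrak B$ be the cube of side $1/(dN)$ centred at this point. Let $\bar u$
and $\sigma^2$ be the mean and the variance of $\log p$ over $p\in\PP$, and put
$$T_0=\gamma_1Y_1^{m_1}e^{m\bar u}=X^{1+o(1)},\qquad
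\mathcal N=\{\n\in\ZZ^d\cap T_0\mathfrak B:\ \n\equiv\n_0\ (\mathrm{mod}\ \W^2)\}.$$
We shall evaluate
$$\Sigma=\sum_{\n\in\mathcal N}\prod_{i=1}^k
(\alpha_i*\beta)\big(\psi_i(\n)/\gamma_i\big).$$
Let $\Sigma^\sharp$ denote the same sum with $\beta^\sharp$ in place of $\beta$.

\begin{proposition}\label{p:compare}
We have $|\Sigma-\Sigma^\sharp|\leq X^{d-k+o(1)}D^{-2^{-k}}$.
\end{proposition}

\begin{proof}
Grouping the blocks of $\alpha_i$ into sets of $C^jm_0$ blocks, for
$1\leq j\leq k$, expresses $L^{m_1}\alpha_i$ as a convolution of $1$-bounded
functions on the intervals $[D^{C^j}]$. By Lemmas \ref{l:b} and \ref{l:major},
there is $1\leq Z=X^{o(1)}$ such that $B(\beta-\beta^\sharp)/Z$ is $1$-bounded and
satisfies \eqref{eq:major}. Proposition \ref{p:gowers} therefore gives
\begin{equation}\label{eq:unif}
X^{-(k+1)/2^k}\|\alpha_i*(\beta-\beta^\sharp)\|_{U^k}\leq X^{-1+o(1)}D^{-2^{-k}}.
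\end{equation}
By the divisor bound, $\alpha_i*\beta^\sharp$ is at most $X^{-1+o(1)}$ in modulus,
like $\alpha_i*\beta$. Dilating a function by $\gamma_i$ changes neither its
supremum nor its $U^k$ norm.

It remains to apply the generalised von Neumann inequality. Choose a prime
$p^*=X^{1+o(1)}$ so large that the sums and norms above may be computed modulo
$p^*$. For at most $k+1$ forms with pairwise independent linear parts over
$\ZZ/p^*\ZZ$, one has
$$\Big|\EE_{\n}\prod_if_i(\psi_i(\n))\Big|\leq
\|f_j\|_{U^k(\ZZ/p^*\ZZ)}\prod_{i\neq j}\|f_i\|_\infty .$$
Indeed, shift $\n$ by $\sum_{i\neq j}y_i\vv_i$, where $\psi_i$ is constant along
$\vv_i$ and $\psi_j$ is not, and use \eqref{eq:box}.

The Fourier coefficients of $\1_{\mathcal N}$ have total mass $O((\log X)^d)$.
Each additive character is a function of one linear form. Either this form can be
added to the system, or the character can be absorbed into one of the $f_i$
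without changing its norms. Replacing $\beta$ by $\beta^\sharp$ in one factor at
a time, and using \eqref{eq:unif}, gives the result.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}
We will show that
\begin{equation}\label{eq:goal}
\Sigma^\sharp=(1+o(1))\Big(\frac{\W}{\phi(\W)}\frac{|G|}{\sigma\sqrt{2\pi m}}\Big)^k
\ \W^{-2d}\int_{T_0\mathfrak B}\prod_{i=1}^k\frac{\gamma_i}{\psi_i(\y)}\,\mathrm d\y .
\end{equation}
We have $\Sigma^\sharp=\sum_{\mathbf a}\Sigma^\sharp_{\mathbf a}\prod_i\alpha_i(a_i)$,
where
$$\Sigma^\sharp_{\mathbf a}=\sum_{\n\in\mathcal N,\ a_i\mid\psi_i(\n)\ \forall i}\
\prod_i\beta^\sharp(x_i(\n)),\qquad x_i(\n)=\frac{\psi_i(\n)}{\gamma_ia_i}.$$
It suffices to prove the formula \eqref{eq:goal} for each
$\Sigma^\sharp_{\mathbf a}$, uniformly for $a_i$ in the support of $\alpha_i$. Fix
such a tuple $\mathbf a$. The product $a_1\cdots a_k$ is square-free and coprime
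to $\W$. So the congruence conditions on $\n$ define a coset $\mathcal L$ of a
lattice of index $\W^{2d}a_1\cdots a_k$.

\subsection{The archimedean factor}
Since $\log a_i=m_1\log Y_1+O(1)$, Proposition \ref{p:W}(1) gives
\begin{equation}\label{eq:logx}
\log x_i(\y)=m\bar u+O(\Delta^4)\qquad(\y\in T_0\mathfrak B).
\end{equation}
The set $\PP$ consists of at least $Y/\Delta$ distinct integers in $(Y,2Y]$.
Hence $\sigma$, $\bar u-\log Y$ and $\log2Y-\bar u$ are all $\gg1/\Delta$, and
$\sigma\leq1$. In particular $\eta(\log x_i)=1$.

\begin{lemma}\label{l:clt}
Let $t$ run over $\frac{2\pi}{\ell}\ZZ\cap[-1,1]$. Then
$\ell^{-1}\sum_t\lambda(1,t)^{m/2}\ll1/(\sigma\sqrt m)$. If
$u=m\bar u+O(\Delta^4)$, then
$$\frac1\ell\sum_te^{-itu}\prod_{l\leq m}P_l(1,t)=\frac{1+o(1)}{\sigma\sqrt{2\pi m}} .$$
\end{lemma}

\begin{proof}
By \eqref{eq:blocks} we may replace each $P_l$ by $P$, at a negligible cost
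$O(mY^{-1/4})$. For $|t|\leq1$ we have
$$1-|P(1,t)|^2=\EE_{p,p'\in\PP}\big(1-\cos(t\log(p/p'))\big)\gg\sigma^2t^2 .$$
This gives the first claim. As $m\geq\Delta^{200}$, it also shows that the terms
with $|t|>m^{-2/5}$ are negligible in the second. For the other terms we use
$P(1,t)=\exp(it\bar u-\sigma^2t^2/2+O(|t|^3))$, which yields
$e^{-itu}P(1,t)^m=(1+o(1))e^{-m\sigma^2t^2/2}$. Comparison with the Gaussian
integral finishes the proof.
\end{proof}

\subsection{The local factors}
Write $\EE_{\mathcal L}$ for the mean value of a periodic function on
$\mathcal L$. For characters $\chi_1,\dots,\chi_k$ occurring in $\Omega_1$, put
$$E(\boldsymbol\chi,\mathbf r)=\EE_{\mathcal L}\prod_i\rho_{\chi_i}(x_i)
\frac{c_{r_i}(x_i)}{\phi(r_i)},\qquad
\Xi(\boldsymbol\chi)=\sum_{\mathbf r}|E(\boldsymbol\chi,\mathbf r)|\prod_i\kappa(r_i).$$
Here $r_i$ runs over all cube-free integers coprime to $q_{\chi_i}\W$.

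\begin{lemma}\label{l:local}
We always have $\Xi(\boldsymbol\chi)\leq Y$. If all the $\chi_i$ lie in $G$, then
the terms with $\mathbf r\neq(1,\dots,1)$ contribute $o((\W/\phi(\W))^k)$ to
$\Xi(\boldsymbol\chi)$.
\end{lemma}

\begin{proof}
Once the constants $q_{\chi_i}\W/\phi(q_{\chi_i}\W)\ll\log X$ are taken out,
$\Xi$ is an Euler product. Its factors at the primes $p\mid\W$ are at most $1$.

Let $p\nmid\W$. On $\mathcal L$, each $x_i$ is uniformly distributed in $\ZZ_p$.
If also $p\nmid a_1\cdots a_k$, then the $x_i$ are pairwise independent. For
$e\in\{1,2\}$, the function $c_{p^e}(x)/\phi(p^e)$ has mean zero and is bounded in
modulus by $\1_{p\mid x}+2/p$.

Suppose first that $p$ divides neither $a_1\cdots a_k$ nor any $q_{\chi_i}$. The
terms of the factor at $p$ in which exactly one $r_i$ exceeds $1$ then vanish.
The other non-trivial terms are $O(\kappa(p)^kp^{-2})$, by pairwise independence.
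The product of these factors is $1+O(\Delta^{-1}+Y^{-1+o(1)})$.

The remaining primes lie outside $\mathcal B$, and their factors are
$1+O(1/p)$ or smaller. The primes dividing $a_1\cdots a_k$ contribute $1+O(M/Y)$
in total, and those dividing some $q_{\chi_i}$ contribute $(\log X)^{O(1)}$. The
latter primes do not occur if all the $\chi_i$ lie in $G$, because $Q\mid\W$. Both
claims now follow from \eqref{eq:sizes}.
\end{proof}

\subsection{Completion of the proof}
Insert the definition of $\beta^\sharp$ into $\Sigma^\sharp_{\mathbf a}$. This
gives $R^{O(1)}$ terms. Each is the sum over $\mathcal L\cap T_0\mathfrak B$ of
$\prod_ix_i^{-1-it_i}$ times a periodic function whose period and size are
$R^{O(1)}$. Splitting into residue classes and comparing with an integral, we
obtain
\begin{equation}\label{eq:int}
\Sigma^\sharp_{\mathbf a}=\W^{-2d}\int_{T_0\mathfrak B}\mathfrak S(\y)
\prod_i\frac{\gamma_i}{\psi_i(\y)}\,\mathrm d\y+O(R^{O(1)}X^{d-k-1+o(1)}),
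\end{equation}
where
$$\mathfrak S(\y)=\sum_{(\chi_i,t_i)\in\Omega_1}\ \sum_{r_i\leq R,\ (r_i,q_{\chi_i}\W)=1}
E(\boldsymbol\chi,\mathbf r)\prod_i\frac{b_{r_i}(\chi_i,t_i)}{\ell}x_i(\y)^{-it_i}.$$
The exponent of $R$ in \eqref{eq:int} does not depend on $K$, so the error term is
$O(X^{d-k-1/2})$ if $K$ is large. We divide $\mathfrak S(\y)$ into three parts.

Suppose first that some $(\chi_i,t_i)$ lies outside $\Omega_0$. Lemma \ref{l:gap}
and \eqref{eq:blocks} give $\lambda(\chi_i,t_i)\leq1-\frac12\Delta^{-20}$. By
Lemmas \ref{l:b} and \ref{l:local}, such terms contribute at most
$Y^{k+1}\exp(-m/(4\Delta^{20}))=o(m^{-k})$.

Suppose next that all pairs lie in $\Omega_0$ and that
$\mathbf r\neq(1,\dots,1)$. For $\chi\in G$ we have
$\lambda(\chi,t)=\lambda(1,t)$. By Lemmas \ref{l:b}, \ref{l:clt} and
\ref{l:local}, these terms contribute
$$o\bigg(\Big(\frac{\W}{\phi(\W)}\frac{|G|}{\sigma\sqrt m}\Big)^k\bigg).$$

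Finally, let all pairs lie in $\Omega_0$ and let $\mathbf r=(1,\dots,1)$. Suppose
that $\chi\in G$ takes the value $\zeta$ on $\PP$. Then
$b_1(\chi,t)=\zeta^m\prod_lP_l(1,t)$. By Proposition \ref{p:W}(2), we have
$\overline{\chi(x_i)}=\chi(a_i)=\zeta^{m_1}$ on $\mathcal L$. Since $|G|$ divides
$m+m_1$, these two roots of unity cancel. By \eqref{eq:logx} and Lemma
\ref{l:clt}, this part of $\mathfrak S(\y)$ equals
$$\prod_i\bigg(\frac{\W}{\phi(\W)}\frac{|G|}{\ell}\sum_{|t|\leq1}x_i(\y)^{-it}
\prod_lP_l(1,t)\bigg)
=(1+o(1))\Big(\frac{\W}{\phi(\W)}\frac{|G|}{\sigma\sqrt{2\pi m}}\Big)^k .$$

The main term in \eqref{eq:goal} is $X^{d-k+o(1)}$, so it dominates the error
term in \eqref{eq:int}, and \eqref{eq:goal} follows. Since $D$ is at least a fixed
power of $X$, Proposition \ref{p:compare} shows that $\Sigma$ satisfies the same
asymptotic formula. Each term of $\Sigma$ is at most $X^{-k+o(1)}$. Hence there are
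$X^{d-o(1)}$ points $\n\in\mathcal N$ at which every $\psi_i(\n)/\gamma_i$ is a
product of $M$ distinct primes of $S$. These points lie in $[-T,T]^d$ for some
$T=X^{1+o(1)}$, and $N\leq T\leq\exp(N^{o(1)})$ by \eqref{eq:sizes}. This
contradicts the choice of our sequence of counterexamples, and proves Theorem
\ref{t:main}. \qed

\begin{proof}[Proof of Corollary \ref{c:ap}]
For (1), run the same argument with $\psi_i(\n)=n_1+(i-1)n_2$. The conclusion of
Proposition \ref{p:W} holds with $\gamma_i=1$ and $\n_0=(1,0)$. We obtain
$X^{2-o(1)}$ progressions of products of $M$ distinct primes of $S$, and at most
$X$ of them are trivial.

For (2), let $f$ be the function in question, and let $S$ be the set of primes
$p\leq N$ with $f(p)\neq0$. Every $n\leq N$ with $f(n)\neq0$ is a square-full
number times an element of $\gen$. Only $O(N^{1-3c/2})$ integers up to $N$ have a
square-full divisor exceeding $N^{3c}$. So $S$ is $(N,5c)$-dense, and (1) applies
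if $c$ is small enough.
\end{proof}

\end{document}
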